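\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ks}{ks}
\def\cO{\mathcal{O}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}
\def\cH{\mathcal{H}}\def\cc{\mathfrak{c}}\def\bb{\mathfrak{b}}
\def\CC{\mathbf{C}}\def\PP{\mathbb{P}}\def\Lotimes{\otimes^{L}}

\title{Non-Fourier-Mukai functors with $A_n$-lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
An exact functor between the derived categories of two smooth projective
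varieties is Fourier-Mukai precisely when it lifts to an $A_\infty$-functor.
Let $d\ge2$ be the smaller of the two dimensions. We show that a lift to an
$A_{2d}$-functor is enough, and that for every $d$ there are complex varieties
for which a lift to an $A_{2d-1}$-functor is not. If $d\ge3$ then every pair
of varieties, over every field, carries a functor which has an $A_d$-lift and
differs on objects from all Fourier-Mukai functors and all functors with a
spectral lift. This bound is optimal as well.
\end{abstract}
\maketitle

\section{Introduction}
We work over a field $k$ of any characteristic. Varieties are smooth,
projective and connected, and $D^b(X)$ is the bounded derived category of
coherent sheaves on $X$. Functors are $k$-linear unless we say otherwise.

Our starting point is Orlov's representability theorem.
\begin{theorem}\cite[Thm 2.2]{Or}
A fully faithful exact functor $D^b(X)\to D^b(Y)$ is isomorphic to the
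Fourier-Mukai functor $\Phi_\cK$ of some $\cK\in D^b(X\times Y)$.
\end{theorem}
Rizzardo, Van den Bergh and Neeman \cite[Thm 1.4]{RVN} showed that full
faithfulness cannot be dropped. Their functor goes from a quadric threefold to
$\PP^4$, in characteristic zero, and for $k=\mathbb Q$ it has no spectral
lift. Further examples were found by Vologodsky over $\mathbb F_p$ \cite{Vo},
by Raedschelders, Rizzardo and Van den Bergh for sources of dimension $\ge3$
with a tilting bundle \cite{RRV}, by K\"ung for odd-dimensional quadrics
\cite{Ku}, and by Canonaco and Ornaghi between $\PP^2$ and $\PP^1$ \cite{CO}.

There is a natural way to measure how close an exact functor comes to being
Fourier-Mukai. An \emph{$A_n$-lift} of it consists of the first $n$ Taylor
coefficients of an $A_\infty$-functor between the enhancements, subject to the
equations with at most $n$ inputs. Every exact functor has an $A_2$-lift, and
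the Fourier-Mukai functors are those with an $A_\infty$-lift. The functor of
\cite{RVN} fails at the first opportunity: it is detected by an obstruction
$o_3$, so it has no $A_3$-lift. As far as we know, none of the other examples
has been shown to have one.

\emph{We determine how much coherence a non-Fourier-Mukai functor can have,
in terms of the dimension.} Say that $\Psi$ and $\Phi$ \emph{agree on objects}
if $\Psi(E)\cong\Phi(E)$ for all $E$, with no naturality required.

\begin{theorem}\label{thmA}
Let $n\ge3$ and $d\ge1$.
\begin{enumerate}
\item Assume $n\ge2d$. If $\min(\dim X,\dim Y)\le d$ then every exact functor
$D^b(X)\to D^b(Y)$ with an $A_n$-lift is Fourier-Mukai.
\item Assume $n<2d$. Let $k$ have characteristic zero and let $X$ be the
$d$-th power of an elliptic curve whose $j$-invariant is transcendental over
$\mathbb Q$. Then $D^b(X)$ has an exact endofunctor with an $A_n$-lift which
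does not agree on objects with any Fourier-Mukai functor.
\end{enumerate}
\end{theorem}
Similar examples exist in positive characteristic (\S\ref{secKS}).

Our second result concerns all pairs of varieties and all fields. Call a
functor \emph{topological} if it is induced by an exact functor, not
necessarily $k$-linear, between the underlying stable $\infty$-categories.
Functors with a spectral lift in the sense of \cite[App.~B]{RVN} are
topological by \cite{BGT}.

\begin{theorem}\label{thmB}
\begin{enumerate}
\item Let $n\ge3$ and $\dim X,\dim Y\ge n$. There is an exact functor
$D^b(X)\to D^b(Y)$ with an $A_n$-lift which does not agree on objects with any
Fourier-Mukai functor, nor with any topological functor.
\item Let $d\ge1$. Assume that $X$ or $Y$ has a tilting bundle whose
endomorphism algebra has Hochschild dimension $\le d$. Then an exact functor
$D^b(X)\to D^b(Y)$ with an $A_{d+1}$-lift agrees on objects with a
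Fourier-Mukai functor, and one with an $A_{d+2}$-lift is Fourier-Mukai.
\end{enumerate}
\end{theorem}
Part (2) applies to $\PP^d$, so the dimension bound in (1) is optimal.
\begin{corollary}
Let $n\ge3$ and $a,b\ge1$. There is an exact functor $D^b(\PP^a)\to
D^b(\PP^b)$ with an $A_n$-lift which agrees on objects with no Fourier-Mukai
functor if and only if $n\le\min(a,b)$.
\end{corollary}
Likewise, for the pair of varieties used in \cite{RVN} such a functor exists
for $n=3$ and not for $n=4$.

Let us explain the construction. Let $X$ have dimension $d\ge2$ and canonical
bundle $\omega$, and let $I$ be the ideal of a finite set $Z\subset X$. A
morphism of kernels $\Delta_*I\to\Delta_*\omega^2[2d-1]$ has a ``residue'' at
each point of $Z$, and by Serre duality the residues add up to zero. We
construct a transformation
\[
\theta:I\Lotimes-\ \longrightarrow\ \omega^2\otimes-[2d-1]
\]
which is coherent up to order $n$ and has exactly one non-zero residue. Our
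functor is the fibre of $\theta$.

The obstruction against $\theta$ is the generator $\eta$ of
$\HH^{2d}(X,\omega^2)$, the class on which \cite{RVN} is also based. We need
$\eta$ to vanish on certain Hochschild cycles of length $\le n$. For Theorem
\ref{thmA} we write $\eta$ as a product of $d$ Kodaira-Spencer classes of
derivations of $k$, each of which needs at least two inputs. For Theorem
\ref{thmB} we take $X=\PP^d$, compute $\eta$ as a trace at the generic point,
and choose $Z$ so large that the operators under the trace are nilpotent.

Several ingredients are borrowed. The obstruction theory and the algebra of an
affine covering are taken from \cite{RVN}. Recovering the cohomology of a
kernel from objects and then testing on skyscraper sheaves is the strategy of
\cite{Vo}. The class $\kappa$ in \S\ref{secKS} is the universal obstruction
class of Huybrechts and Thomas \cite{HT}; for elliptic curves the splitting in
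Lemma \ref{lemKS} was found, by another method, by Canonaco and Stellari
\cite{CS}. The use of the generic point to bound lengths from below is in the
spirit of Rouquier \cite{Ro}.

Two questions are left open. We do not know whether a functor on $\PP^d$,
$d\ge2$, with an $A_{d+1}$-lift is Fourier-Mukai as a functor. We also do not
know whether the bound $2d$ is attained when $k$ is algebraic over its prime
field.

\section{Outline}
\begin{itemize}
\item \S\ref{secPre} collects facts on $A_n$-functors and Hochschild complexes.
\item \S\ref{secObs} proves the positive results, Theorems \ref{thmA}(1) and
\ref{thmB}(2). The later sections do not depend on it.
\item \S\ref{secCon} produces a non-Fourier-Mukai functor from a vanishing
condition on Hochschild cycles.
\item \S\ref{secKS} and \S\ref{secP} verify this condition in the two cases we
need.
\item Appendix \ref{secTop} deals with topological functors.
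\end{itemize}

\section{Notation and preliminaries}\label{secPre}
\subsection{Enhancements}
We write $(-)^*$ for the $k$-dual and suppress Koszul signs. We enhance
$D^b(X)$ by the DG-category $\cc_X$ of bounded complexes of vector bundles, in
which $\cc_X(E,E')$ is the \v{C}ech complex of $\mathcal Hom(E,E')$ for a fixed
finite ordered affine covering.

By \cite[Thms 8.9, 8.15]{To} and \cite{LS}, an exact functor is Fourier-Mukai
if and only if it is induced by a quasi-functor, or equivalently by an
$A_\infty$-functor. Moreover
\begin{equation}\label{eqToen}
\HH^*\bigl(\cc_X,\RHom(\Phi_\cK-,\Phi_\cL-)\bigr)
\cong\Ext^*_{X\times Y}(\cK,\cL),
\end{equation}
compatibly with products and with evaluation on objects.

\subsection{$A_n$-functors}
We use strictly unital $A_n$-categories and $A_n$-functors as in
\cite[\S8.1]{RVN}. An $A_n$-lift of $\Psi$ is an $A_n$-functor
$f:\cc_X\to\cc_Y$ with $H^*(f)\cong\Psi$ as graded functors. The existence of
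such a lift is preserved by composition with Fourier-Mukai functors.

\begin{lemma}\cite[Lemma 8.2.1]{RVN}\label{lemObs}
Let $f:\bb\to\bb'$ be an $A_i$-functor between DG-categories, $i\ge2$. If
$\HH^{i+1}(H^*\bb,H^*\bb')=0$ then $f$ extends to an $A_{i+1}$-functor after a
change of its last Taylor coefficient $f_i$.
\end{lemma}

\begin{lemma}\label{lemExact}
An $A_3$-functor $f:\cc_X\to\cc_Y$ induces an exact functor.
\end{lemma}
\begin{proof}
The induced functor is graded, so it commutes with shifts. Let $u:E_1\to E_2$
be closed of degree zero, let $E_3$ be its cone and let $T$ be the two-term
twisted complex given by $u$. There are mutually inverse closed morphisms
$\alpha:T\to E_3$ and $\beta:E_3\to T$. Put $f(T)=\cone f_1(u)$ and
\[
f(\alpha)=f_1(\alpha)+f_2(\alpha,u),\qquad f(\beta)=f_1(\beta)+f_2(u,\beta).
\]
The equations with at most three inputs show that these maps are closed, that
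$f(\alpha)f(\beta)$ is homotopic to $1$, and that $f(\beta)f(\alpha)$ is
homotopic to $1+\nu$, where $\nu$ collects the terms with input
$(u,\beta,\alpha,u)$. The only component of $\nu$ goes from $f(E_1)[1]$ to
$f(E_2)$, so $\nu^2=0$. Hence $f(\alpha)$ and $f(\beta)$ are inverse
isomorphisms in $D^b(Y)$. They identify the standard triangle on $f_1(u)$ with
the image of the standard triangle on $u$.
\end{proof}

Every exact functor $\Psi:D^b(X)\to D^b(Y)$ has an exact left adjoint $G$, as a
consequence of \cite[Thm 1.1]{BV}.

\begin{lemma}\label{lemAdj}
If $\Psi$ has an $A_n$-lift then so does $G$. If $G$ is Fourier-Mukai, or agrees
on objects with a Fourier-Mukai functor, then the same holds for $\Psi$.
\end{lemma}
\begin{proof}
Let $f$ be the lift, and represent the unit by closed maps $\iota:A\to f(GA)$.
Form the comma $A_n$-category with the same objects as $\cc_Y$ and morphisms
\[
(b,a,h)\in\cc_Y(A,A')\oplus\cc_X(GA,GA')\oplus\cc_Y(A,fGA')[-1].
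\]
On the first two components the operations are those of $\cc_Y$ and $\cc_X$.
Up to signs, the third component of $m_1$ is $dh+\iota b-f_1(a)\iota$. That of
$m_i$, $2\le i\le n$, is
$f_{i-1}(a_1,\dots,a_{i-1})h_i+f_i(a_1,\dots,a_i)\iota$, with the additional
term $h_1b_2$ if $i=2$.

The projection to $\cc_Y$ is strict and surjective, and its kernel is acyclic
by adjunction. So it has a section which is an $A_n$-functor: the obstruction
against each successive Taylor coefficient is a cocycle with values in the
kernel. Composing this section with the projection to $\cc_X$ gives a lift
of $G$.

The right adjoint $\Phi'$ of a Fourier-Mukai functor $\Phi$ is Fourier-Mukai.
This settles the case $G\cong\Phi$. If $G$ only agrees with $\Phi$ on objects
then $\dim\Hom(A,\Psi E)=\dim\Hom(A,\Phi'E)$ for all $A$ and $E$. It remains to
recall why the numbers $[A,M]=\dim\Hom(A,M)$ determine $M\in D^b(Y)$. Every
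indecomposable $A$ sits in an Auslander-Reiten triangle $A\to B\to C\to A[1]$
\cite[Thm I.2.4]{RV}. Then $[A,M]-[B,M]+[C,M]$ equals
$\dim(\End A/\operatorname{rad})$ times the sum of the multiplicities of $A$
and $A[1]$ in $M$. These sums determine the multiplicities, since only
finitely many shifts of $A$ occur in $M$.
\end{proof}

\subsection{Hochschild complexes}
For a $\cc_X$-bimodule $B$ let $\CC^\bullet(B)$ be the normalized Hochschild
cochain complex. The \emph{length} of a component is its number of inputs. Let
$\CC^{\ge m}$ be the subcomplex of cochains which vanish in lengths $<m$, and
put $\CC^{\le m}=\CC^\bullet/\CC^{\ge m+1}$. These constructions preserve
quasi-isomorphisms of bimodules.

Assume that $X$ has dimension $d$ and has a rational point. For a coherent
sheaf $M$ let $B_M(E,E')$ be the \v{C}ech complex of
$\mathcal Hom(E,E')\otimes\omega^{-1}\otimes M$. Let $\CC_\bullet(M)$ be the
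normalized Hochschild chain complex of the bimodule $B_M$. It is spanned by
chains $\phi[a_1|\cdots|a_m]$ with $\phi$ in $B_M$ and the $a_i$ in $\cc_X$.
Those with $m\le n$ span a subcomplex $\CC_{\le n}(M)$, which is an exact
functor of $M$.

By Serre duality the dual bimodule of $B_M$ is quasi-isomorphic to
$\RHom(M\Lotimes-,\omega^2\otimes-)[d]$. Hence
\begin{equation}\label{eqDual}
H_j(\CC_{\le n}(M))^*\cong
H^{d+j}\bigl(\CC^{\le n}(\RHom(M\Lotimes-,\omega^2\otimes-))\bigr),
\end{equation}
naturally in $M$ and in $n\le\infty$. For $n=\infty$ the right side is
$\Ext^{d+j}(\Delta_*M,\Delta_*\omega^2)$, by \eqref{eqToen}. In particular
$H_d(\CC_\bullet(\cO))$ is dual to $\Ext^{2d}(\cO_\Delta,\Delta_*\omega^2)$,
which is one-dimensional by Serre duality on $X\times X$.

\section{Obstruction theory}\label{secObs}
\begin{proposition}\label{propUpper}
Let $R$ be a left noetherian algebra and let
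$w:D^b(Y)\to D^b(\operatorname{mod}R)$ be a fully faithful functor, induced by
a DG-functor from $\cc_Y$ to complexes of $R$-modules. Assume that the modules
$H^i(wA)$ lie in the essential image of $w$, and that $\Ext^s_R$ vanishes
between any two of them for $s>d$.

Let $n\ge2$ be at least the Hochschild dimension of $R$, and let
$\Psi:D^b(X)\to D^b(Y)$ be an exact functor with an $A_n$-lift $f$. If
$n\ge d+1$ then $\Psi$ agrees on objects with a Fourier-Mukai functor. If
$n\ge d+2$ then $\Psi$ is Fourier-Mukai.
\end{proposition}
\begin{proof}
\emph{Step 1: extending the double dual.}
Put $\bb=\cc_X\otimes R$ and $M(E)=wf(E)$. Then $M$ is an $A_n$-functor from
$\bb$ to complexes of vector spaces, with
\[
M_i(a_1\otimes r_1,\dots,a_i\otimes r_i)=r_1\cdots r_i\,wf_i(a_1,\dots,a_i).
\]
Let $H=H^*M$. Since $\Psi$ is exact, $H$ is a homological functor on $D^b(X)$,
and so it is a flat $H^*\cc_X$-module \cite[Lemma 2.7]{Kr}. Its $k$-dual $H'$
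is therefore injective over $H^*\cc_X$. It follows that
\[
\HH^s(H^*\bb^\circ,\Hom_k(H',H'))=\Ext^s_{H^*\bb^\circ}(H',H')
=\HH^s(R^\circ,\End^*_{H^*\cc_X^\circ}(H')),
\]
which vanishes for $s>n$. By repeated use of Lemma \ref{lemObs}, the dual of $M$
extends to an $A_\infty$-module over $\bb^\circ$ with the same Taylor
coefficients up to order $n-1$.

Dualize again, and choose an $A_\infty$-quasi-isomorphism from the result to a
DG-module $N$ over $\bb$ \cite{Le}. Composing it with the inclusion
$M\to M^{**}$ gives maps $\alpha_0,\dots,\alpha_{n-1}$ which satisfy those
equations of an $A_\infty$-morphism $M\to N$ that have at most $n-1$ inputs
from $\bb$. On cohomology $\alpha_0$ is the inclusion $H\to H^{**}$.

\emph{Step 2: obtaining $R$-linear maps.}
Let $L$ be a module in the essential image of $w$ and let $A\in D^b(Y)$.
Resolving $wA$ by finitely generated free modules gives
\begin{equation}\label{eqBidual}
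\Ext^s_R(wA,L^{**})=\Ext^s_R(wA,L)^{**}=\Ext^s_R(wA,L),
\end{equation}
because the last space is finite dimensional.

For $E,E'\in\cc_X$ let $K^\bullet$ be the bar complex which computes
$\RHom_R(M(E),N(E'))$, filtered by the number of inputs from $R$. The second
page of its spectral sequence is $\Ext^s_R(H(E),H(E')^{**})$, and this vanishes
for $s>d$ by \eqref{eqBidual}. By successive approximation, for $s>d$ every
cocycle in $K^{\ge s}$ is the coboundary of an element of $K^{\ge s-1}$. The
long exact sequences now give the following.
\begin{enumerate}
\item[(a)] If $n\ge d+1$, a class in $H^*(K^{\le n-2})$ which lifts to
$H^*(K^{\le n-1})$ lifts to $H^*(K^\bullet)$.
\item[(b)] If $n\ge d+2$, the map $H^*(K^\bullet)\to H^*(K^{\le n-2})$ is
injective.
\end{enumerate}
Evaluating $\alpha$ on inputs $1_E\otimes r$ gives a cocycle $\alpha_E$ in
$K^{\le n-1}$, for $E'=E$. By (a) there is a morphism
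$\gamma_E:w\Psi(E)\to N(E)$ in $D(R)$ with the same class in $K^{\le n-2}$. In
particular $\gamma_E$ induces $H(E)\to H(E)^{**}$ on cohomology.

Let $a:E\to E'$ be closed, of any degree. The cochain
\[
(r_1,\dots,r_i)\mapsto
\sum_j\pm\alpha_{i+1}(r_1,\dots,r_j,a,r_{j+1},\dots,r_i),\qquad i\le n-2,
\]
is a homotopy in $K^{\le n-2}$ between $N(a)\alpha_E$ and $\alpha_{E'}M_1(a)$.
Indeed, in the equations for $\alpha$ the terms with an input $a\otimes r_j$
cancel in pairs, and the terms involving $M_l$ with $l\ge2$ vanish by strict
unitality. So if $n\ge d+2$ then $\gamma$ is a natural transformation of graded
functors, by (b).

\emph{Step 3: conclusion.}
By \eqref{eqBidual}, $\gamma_E$ induces isomorphisms
$\Hom^*(A,\Psi E)\cong\Ext^*_R(wA,N(E))$. Thus the DG-bimodule
$(A,E)\mapsto\RHom_R(wA,N(E))$ is a quasi-functor. The corresponding
Fourier-Mukai functor agrees with $\Psi$ on objects. If $\gamma$ is natural, it
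is isomorphic to $\Psi$ as a graded functor, that is, as an exact functor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(2)]
By Lemma \ref{lemAdj} we may assume that the tilting bundle $T$ lives on $Y$.
Apply Proposition \ref{propUpper} with $R=\End(T)^\circ$ and $w=\RHom(T,-)$.
The global dimension of $R$ is at most its Hochschild dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(1)]
By Lemma \ref{lemAdj} we may assume $\dim Y\le d$. Cover $Y$ by affine opens
$U_0,\dots,U_d$, and for $\emptyset\ne S\subset\{0,\dots,d\}$ put
$U_S=\bigcap_{i\in S}U_i$. Let $R=\bigoplus_{S\subset S'}\cO(U_{S'})$ be the
algebra whose left modules are the presheaves of modules on this covering. It
is left noetherian. The exact functor $w(A)=(A(U_S))_S$ is fully faithful on
derived categories \cite[\S9.3]{RVN}, so it satisfies the hypotheses of
Proposition \ref{propUpper}.

Write $R=R_0\oplus R_+$, where $R_0=\prod_S\cO(U_S)$ and $R_+$ is the sum of
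the terms with $S\ne S'$. The normalized bar resolution of $R$ relative to
$R_0$ has terms $R\otimes_{R_0}R_+^{\otimes_{R_0}j}\otimes_{R_0}R$ with
$j\le d$. The $R_0$-bimodule in the middle is a sum of coordinate rings of
graphs of inclusions $U_{S'}\subset U_S$. These graphs are regularly embedded
of codimension $\le d$, so the bimodule has projective dimension $\le d$. As
$R$ is flat over $R_0$ on both sides, its Hochschild dimension is at most
$2d$. Finally, $n\ge\max(3,2d)$ implies $n\ge d+2$.
\end{proof}

\section{Construction of a functor}\label{secCon}
In this section $X$ has dimension $d\ge2$, and $Z\subset X$ is a finite
\'etale subscheme with ideal $I$ which contains a rational point $o$. Consider
the following condition.
\begin{itemize}
\item[$(*_n)$] Every cycle of degree $d$ in
$\CC_{\le0}(\cO)+\CC_{\le n}(I)$ has class zero in $H_d(\CC_\bullet(\cO))$.
\end{itemize}
For a rational point $z$, adjunction gives an isomorphism, natural in $\cK$,
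\begin{equation}\label{eqPoint}
\Hom^i(\cO_z,\Phi_\cK(\cO_z))\cong\Ext^{i+d}_{X\times X}(\cO_{(z,z)},\cK).
\end{equation}

\subsection{Prescribing residues}
\begin{proposition}\label{propCon}
Assume $(*_n)$ with $n\ge3$. There is an exact endofunctor $F$ of $D^b(X)$ with
an $A_n$-lift and distinguished triangles
\begin{equation}\label{eqTri}
\omega^2\otimes E[2d-2]\to F(E)\to I\Lotimes E
\xrightarrow{\theta_E}\omega^2\otimes E[2d-1]
\end{equation}
such that $\Hom^*(\cO_o,\theta_{\cO_o})\ne0$ and $\theta_{\cO_z}=0$ for all
$z\in Z\setminus\{o\}$.
\end{proposition}
\begin{proof}
For $z\in Z$, evaluation on $\cO_z$ is an isomorphism
\begin{equation}\label{eqEv}
\Ext^{2d}(\Delta_*\cO_z,\Delta_*\omega^2)\to
\Hom(\cO_z\Lotimes\cO_z,\omega^2\otimes\cO_z[2d]).
\end{equation}
To see this we may extend scalars and assume $z$ rational. Then both sides are
one-dimensional, and by \eqref{eqPoint} a non-zero class on the left induces a
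non-zero map on $\Hom^*(\cO_z,-)$. Dually, the space
$Q=\bigoplus_{z\in Z}H^{-d}B_{\cO_Z}(\cO_z,\cO_z)$ of classes of length zero
injects into $H_d(\CC_\bullet(\cO_Z))$.

Since $d\ge2$ and $B_\cO(\cO_z,\cO_z)$ has no cohomology in negative degrees,
the connecting map identifies $Q$ with
$\bigoplus_zH^{1-d}B_I(\cO_z,\cO_z)$. We claim that the resulting map
$Q\to H_{d-1}(\CC_{\le n}(I))$ is injective. Represent $y\in Q$ by a cycle and
lift it to $\tilde y\in\CC_{\le0}(\cO)$. If $y$ is in the kernel, there is
$v\in\CC_{\le n}(I)$ such that $\tilde y-v$ is a cycle. By $(*_n)$ this cycle
is a boundary in $\CC_\bullet(\cO)$. So $y$ dies in $H_d(\CC_\bullet(\cO_Z))$,
and $y=0$.

By \eqref{eqDual} the claim says that evaluation
\[
H^{2d-1}\bigl(\CC^{\le n}(\RHom(I\Lotimes-,\omega^2\otimes-))\bigr)\to
\bigoplus_{z\in Z}\Hom(I\Lotimes\cO_z,\omega^2\otimes\cO_z[2d-1])
\]
is surjective. Choose a cocycle $\theta=(\theta_0,\dots,\theta_n)$ whose value
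is non-zero at $o$ and zero at the other points. Composing its value at $o$
with the connecting map gives a non-zero element of the right side of
\eqref{eqEv}. Hence this value is non-zero on $\Hom^*(\cO_o,-)$.

Replace $I$ by a finite locally free resolution, so that the source and target
of $\theta$ are DG-functors. Let $f(E)=\cone(\theta_0(E))[-1]$. Let $f_1$ be
the triangular matrix with these two DG-functors on the diagonal and $\theta_1$
in the corner. For $2\le i\le n$ let $f_i$ have $\theta_i$ in the corner and
zero elsewhere. The $A_\infty$-equation for $f$ with $i\le n$ inputs is the
cocycle equation for $\theta$ in length $i$. So $f$ is an $A_n$-functor, and
$F=H^0(f)$ is exact by Lemma \ref{lemExact}.
\end{proof}

\subsection{Absence of a kernel}
Fix a projective embedding of $X$ with coordinates which are linearly
independent on $X$. Let $k_0$ be the prime field. The \emph{test objects} are
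$\cO_Z$ and the sheaves $\cO(m)$ and $\cO_D(m)$, where $D$ is a divisor cut out
by a form with coefficients in $k_0$.

\begin{proposition}\label{propNon}
Let $F$ be as in Proposition \ref{propCon}. Let $\cV,\cW$ be vector bundles
such that $\cU=\cV\otimes\cW$ has a section which is non-zero at $o$ and
$\cU^\vee$ is globally generated. Then no Fourier-Mukai functor agrees with
$G=\cW\otimes F(\cV\otimes-)$ on all test objects.
\end{proposition}
\begin{proof}
Suppose that $\Phi_\cK$ does.

\emph{Step 1: the cohomology of $\cK$.}
Let $x_i,y_i$ be the coordinates on the two factors of $X\times X$ and let $q$
be the second projection. For $m\gg0$ we have
$H^i\Phi_\cK(\cO(m))=q_*(H^i(\cK)(m,0))$. By \eqref{eqTri}, $\cK$ has
cohomology only in degrees $0$ and $2-2d$. Let $\cH$ be one of these two
sheaves. Then $q_*\cH(m,0)\cong M(m)$ for $m\gg0$, where $M$ is the torsion
free sheaf $I\otimes\cU$ or $\omega^2\otimes\cU$ respectively. We show that
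$\cH\cong\Delta_*M$.

Let $p$ be a form of degree $e$ over $k_0$ which cuts out a divisor $D$. The
cohomology sheaves of $G(\cO_D(m))$ are killed by $p$, and for $m\gg0$ one of
them is isomorphic to $q_*((\cH/p(x)\cH)(m,0))$. So the image of
$p(y):\cH(0,-e)\to\cH$ lies in the image of $p(x):\cH(-e,0)\to\cH$. The first
map is injective because $M$ is torsion free. The two sources have the same
Hilbert polynomial because $\chi(\cH(a,b))=\chi(M(a+b))$. Hence both maps are
injective with the same image, and $p(x)/p(y)$ is an isomorphism
$\cH(-e,0)\to\cH(0,-e)$.

Fix $i>0$ and put $s=x_i/x_0$ and $t=y_i/y_0$. We have shown that $g(s)/g(t)$
lies in the finite dimensional algebra $\End(\cH)$ for every non-zero
$g\in k_0[T]$. On the generic fibre of $q_*\cH(m,0)$, the element $s$ is a
linear operator and $t$ is a scalar which is transcendental over $k$. Taking
$g=T$ and $g=T+1$, we see that an eigenvalue $\sigma$ of $s$ satisfies
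$\sigma=ct$ and $\sigma+1=c'(t+1)$ with $c,c'\in\bar k$. So $\sigma=t$, and
$\epsilon=s-t$ is nilpotent. If $\epsilon\ne0$, choose $v$ with
$\epsilon v\ne0=\epsilon^2v$. Then
\[
\frac{g(s)}{g(t)}\,v=v+\frac{g'(t)}{g(t)}\,\epsilon v .
\]
This is impossible, since the functions $g'/g$ span an infinite dimensional
space over $k$. So $s=t$ for every $i$. As $M$ is torsion free, all
$x_iy_j-x_jy_i$ kill $\cH$. Thus $\cH\cong\Delta_*M$.

\emph{Step 2: the residues.}
By Step 1, $\cK$ is the fibre of a morphism
\[
\theta':\Delta_*(I\otimes\cU)\to\Delta_*(\omega^2\otimes\cU)[2d-1].
\]
Both $\Phi_\cK(\cO_z)$ and $G(\cO_z)$ are supported at $z$, so the test object
$\cO_Z$ shows that they are isomorphic for each $z\in Z$. From now on only
these isomorphisms of objects are used, and we extend scalars to $\bar k$.

Compose $\theta'$ with the connecting map from $\Delta_*(\cU|_Z)[-1]$. By
Serre duality the composite is a linear form
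$(b_z)\mapsto\sum_z\operatorname{tr}(\rho_zb_z)$ on
\[
\Hom(\Delta_*\cU,\Delta_*(\cU|_Z))=\bigoplus_z\End(\cU|_z),
\]
for certain $\rho_z\in\End(\cU|_z)$. This form vanishes on the image of
$\End(\cU)$, since consecutive maps in a triangle compose to zero.

Consider the map induced by $\theta'$ on $\Ext^i(\cO_{(z,z)},-)$. Its source is
zero for $i\le0$ and its target is zero for $i\ge2$. For $i=1$ it is
identified with $\rho_z$, because $\Delta_*\cU$ has depth $d\ge2$. By
\eqref{eqPoint},
\[
\dim\Hom^*(\cO_z,\Phi_\cK(\cO_z))=e_z-2\operatorname{rk}\rho_z,
\]
where $e_z$ is the value for $\theta'=0$. For $G$ the corresponding dimension
is $e_z$ if $z\ne o$, as \eqref{eqTri} splits there. At $o$ it is at most
$e_o-2\operatorname{rk}\cU$, as $G(\cO_o)$ is a sum of $\operatorname{rk}\cU$
copies of $F(\cO_o)$. So $\rho_o$ is invertible and all other $\rho_z$ vanish.

It follows that $\operatorname{tr}(\rho_ob(o))=0$ for all $b\in\End(\cU)$.
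Take $b=u\otimes\ell$, where $u\in H^0(\cU)$ is non-zero at $o$ and $\ell$ runs
through $H^0(\cU^\vee)$. We find $\rho_ou(o)=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thmA}(2)}\label{secKS}
Let $\partial$ be a derivation of the field $k$. Pushing out the exact sequence
\[
0\to\Omega_{k/\mathbb Z}\otimes_k\cO\to\Omega_{X/\mathbb Z}
\to\Omega_{X/k}\to0
\]
along $\partial$ gives an extension
$0\to\cO\to\tilde\Omega\to\Omega_{X/k}\to0$. Its class is the Kodaira-Spencer
class $\ks(\partial)\in H^1(X,T_X)$. The differential
$\mathrm d:\cO\to\Omega_{X/k}$ lifts to a derivation
$\tilde{\mathrm d}:\cO\to\tilde\Omega$, which is in general not $k$-linear.

For a derivation $\delta:\cO\to M$ let $P(\delta)$ be the sheaf of
$\cO$-bimodules $\cO\oplus M$ with
\[
a(b,m)=(ab,am),\qquad(b,m)a=(ab,am+b\,\delta a).
\]
Then $P(\mathrm d)$ is the structure sheaf of the first neighbourhood of the
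diagonal. Let $\kappa(\partial)\in\Ext^2_{X\times X}(\cO_\Delta,\cO_\Delta)$ be
the class of
\[
0\to\cO_\Delta\to\Delta_*\tilde\Omega\to P(\mathrm d)\to\cO_\Delta\to0 .
\]
It is the composite of the universal Atiyah class and $\ks(\partial)$.

\begin{lemma}\label{lemKS}
Under \eqref{eqToen}, $\kappa(\partial)$ is represented by a cocycle in
$\CC^{\ge2}(\cc_X)$.
\end{lemma}
\begin{proof}
The fibre of $\kappa(\partial)$ is the complex
$\cK=[\tilde\Omega\to P(\mathrm d)]$ in degrees $-1,0$. Consider the maps of
complexes of bimodules
\[
[\tilde\Omega\to P(\tilde{\mathrm d})]\longrightarrow\cK\longrightarrow\cO .
\]
The first complex need not be $k$-central. All terms are locally free on both
sides and the composite is a quasi-isomorphism. Tensoring with objects of
$D^b(X)$ therefore gives a section of $\Phi_\cK\to\operatorname{id}$, as a
natural transformation of graded functors.

Put $B=\RHom(-,\Phi_\cK-)$. Choosing homotopies which express naturality turns
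the section into a cocycle in $\CC^{\le1}(B)$. Its image in
$H^0(\CC^{\le1}(\cc_X))$ differs from $1$ by a class coming from
$H^0(\CC^{\ge1}/\CC^{\ge2})$. Such a class lifts to $B$, since $B\to\cc_X$ is
surjective on cohomology. Hence $1$ lifts to $H^0(\CC^{\le1}(B))$. Now
$\kappa(\partial)$ is the image of $1$ under the connecting map of the triangle
$\cc_X[1]\to B\to\cc_X$. So it vanishes in $H^2(\CC^{\le1}(\cc_X))$.
\end{proof}

\begin{proposition}\label{propKS}
Let $X$ have dimension $d\ge2$ and a rational point $o$. Assume that
$\ks(\partial_1)\cdots\ks(\partial_d)\ne0$ in $H^d(X,\wedge^dT_X)$ for some
derivations $\partial_i$ of $k$. Then $D^b(X)$ has an exact endofunctor with an
$A_{2d-1}$-lift which agrees on objects with no Fourier-Mukai functor.
\end{proposition}
\begin{proof}
The Atiyah class induces an isomorphism of algebras
$\wedge^*T_X\cong\mathcal Ext^*(\cO_\Delta,\cO_\Delta)$. The local-to-global
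spectral sequence is multiplicative. So
$\kappa=\kappa(\partial_1)\cdots\kappa(\partial_d)$ corresponds, up to sign, to
$\ks(\partial_1)\cdots\ks(\partial_d)$ under
$\Ext^{2d}(\cO_\Delta,\cO_\Delta)=H^d(X,\wedge^dT_X)$. Thus $\kappa\ne0$, and
by Serre duality there is a map $s:\cO_\Delta\to\Delta_*\omega^2$ such that
$\eta=s\kappa$ is non-zero.

Lengths add under the cup product. By Lemma \ref{lemKS}, $\eta$ is represented
by a cocycle in $\CC^{\ge2d}$. By \eqref{eqDual} the map
$H_d(\CC_{\le2d-1}(\cO))\to H_d(\CC_\bullet(\cO))$ is zero. So $(*_{2d-1})$
holds for $Z=\{o\}$. Apply Propositions \ref{propCon} and \ref{propNon} with
$\cV=\cW=\cO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(2)]
We have $d\ge2$, since $3\le n<2d$. Write $X=C^d$ and choose $\partial$ with
$\partial j(C)=1$. The Kodaira-Spencer class $\xi\in H^1(C,T_C)$ is non-zero,
since the corresponding first order deformation has non-constant
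$j$-invariant. On $X$ we have $\ks(\partial)=\xi_1+\dots+\xi_d$, where $\xi_i$
is the copy of $\xi$ on the $i$-th factor. The $\xi_i$ commute and have square
zero. Hence $\ks(\partial)^d=d!\,\xi_1\cdots\xi_d$, which is non-zero by the
K\"unneth formula. Apply Proposition \ref{propKS}.
\end{proof}

In any characteristic one may take $k=k_0(j_1,\dots,j_d)$,
$\partial_i=\partial/\partial j_i$ and $X=\prod_iC_i$, where $C_i$ is defined
over $k_0(j_i)$ and has invariant $j_i$. Then $\ks(\partial_i)=\xi_i$, and no
factorial appears.

\section{Proof of Theorem \ref{thmB}(1)}\label{secP}
\subsection{Projective space}
Let $d\ge2$. On $\PP^d$ use the standard covering and the affine coordinates
$t_i=x_i/x_0$. Choose a monic separable polynomial $g\in k_0[T]$ of degree
$d+2$ with $g(0)=0$. Put
\[
Z=\{g(t_1)=\dots=g(t_d)=0\},
\]
and let $o$ be the origin. Let $K=k(t_1,\dots,t_d)$, write $E_K$ for the
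generic fibre of a complex $E$, and trivialize $\omega^{-1}=\cO(d+1)$ over $K$
by $x_0^{d+1}$.

\begin{lemma}\label{lemNil}
Let $E\in\cc_{\PP^d}$ and $V=H^*(E_K)$. Let $J\subset\End_K(V)$ be the image of
$H^*B_I(E,E)$. Then $J^m=0$ for $m\gg0$.
\end{lemma}
\begin{proof}
By Levitzki's theorem, a multiplicative semigroup of nilpotent matrices is
strictly triangular in some basis. So it suffices to show that a product $\phi$
of $j\ge1$ homogeneous elements of $J$ is nilpotent.

Let $\tilde\PP$ be the blowup of $Z$, with exceptional divisor $e$ and
hyperplane class $h$. Let $A\subset K$ be the local ring of a prime divisor on
$\tilde\PP$. The image $L$ of $H^*(E\otimes A)$ in $V$ is a lattice, and
elements of $J$ map $L$ into $IL\otimes\omega^{-1}$. Hence the $i$-th
coefficient of the characteristic polynomial of $\phi$ is a global section of
$\cO(ij((d+1)h-e))$.

The scheme $Z$ is cut out by forms of degree $d+2$, so $(d+2)h-e$ is base point
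free. But
\[
((d+1)h-e)\cdot((d+2)h-e)^{d-1}=(d+1)(d+2)^{d-1}-(d+2)^d<0 .
\]
So these sections vanish for $i>0$, and $\phi$ is nilpotent.
\end{proof}

\begin{proposition}\label{propP}
The pair $(\PP^d,Z)$ satisfies $(*_d)$.
\end{proposition}
\begin{proof}
Let $\zeta$ be a cycle as in $(*_d)$. Apply Lemma \ref{lemNil} to the direct
sum $E$ of the finitely many objects occurring in $\zeta$. The flag
$V\supset JV\supset J^2V\supset\cdots$ is graded and ends at zero. It is
preserved by $\Ext^*(E,E)$, so it splits along the summands of $E$.

For every object $E'$ choose a homogeneous basis of $H^*(E'_K)$. For the objects
occurring in $\zeta$ take it adapted to the flag, and for $\cO(i)$ take
$x_0^i$. Lift it to cocycles and complete it to a homogeneous basis of $E'_K$
in which the differential has entries $0$ and $1$. Let $D_i$ act on linear maps
between the complexes $E'_K$ by applying $\partial/\partial t_i$ to the matrix
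entries. The $D_i$ are $k$-linear derivations for composition, and they commute
with the differential. Define
\[
c(\phi[a_1|\cdots|a_d])=\pm\operatorname{str}(\phi\,D_1a_1\cdots D_da_d)\in K,
\]
and let $c$ be zero in all other lengths. This is the cap product with the
Hochschild cocycle $D_1\cup\dots\cup D_d$ followed by the supertrace, so it
vanishes on boundaries in $\CC_\bullet(\cO)$.

On the objects $\cO,\dots,\cO(d)$ we have the cycle
\[
\sum_{\sigma\in S_{d+1}}\operatorname{sgn}(\sigma)\,
x_{\sigma(0)}[x_{\sigma(1)}|\cdots|x_{\sigma(d)}],
\]
on which $c$ takes the value $\pm1$. So $c$ is injective on the
one-dimensional space $H_d(\CC_\bullet(\cO))$. It remains to show that
$c(\zeta)=0$.

The component of $\zeta$ of length $d$ has coefficients in $B_I$. It is closed
for the internal differential, because $\zeta$ has no longer components. Up to
an internal boundary, which $c$ kills, it is a sum of chains
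$\phi[a_1|\cdots|a_d]$ with $\phi$ and all $a_i$ closed. (Summands involving an
acyclic object are acyclic.) For such a chain the supertrace may be computed
on $V$. There the $a_i$ preserve the flag, and so do their derivatives, by our
choice of bases. The map $\phi$ lies in $J$, so it sends each step of the flag
into the next. Hence the supertrace is zero.
\end{proof}

\subsection{Arbitrary varieties}
\begin{lemma}\label{lemTransfer}
If $\dim X\ge d$, there are Fourier-Mukai functors
$\alpha_X:D^b(\PP^d)\to D^b(X)$ and $\beta_X:D^b(X)\to D^b(\PP^d)$ such that
$\beta_X\alpha_X\cong\cV_X\otimes-$. Here $\cV_X$ is a vector bundle with a
nowhere vanishing section, and its dual is globally generated.
\end{lemma}
\begin{proof}
Let $i:X'\to X$ be a complete intersection of dimension $d$. Since $X'$ is
Cohen-Macaulay, a suitable power $\cL$ of an ample line bundle on $X$ satisfies
$H^j(X',\cL^{-m})=0$ for $j<d$ and $m\ge1$. Passing to a further power, we may
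assume that $\cL$ has $d+1$ sections on $X$ with no common zero on $X'$. They
define a rational map $X\dashrightarrow\PP^d$ which is regular near $X'$ and
restricts to a finite flat map $\pi:X'\to\PP^d$.

Let the kernel of $\alpha_X$ be the structure sheaf of the closure of the
graph, and put $\beta_X=\pi_*Li^*$. Then $Li^*\alpha_X\cong\pi^*$, so we may
take $\cV_X=\pi_*\cO_{X'}$, with the section $1$. For $1\le j\le d$ the space
$H^j(\cV_X^\vee(-j))$ is dual to $H^{d-j}(X',\cL^{j-d-1})=0$. So $\cV_X^\vee$
is $0$-regular, and therefore globally generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(1)]
Take $d=n$. Propositions \ref{propP} and \ref{propCon} give an exact
endofunctor $F$ of $D^b(\PP^d)$ with an $A_n$-lift. Then
$\Psi=\alpha_YF\beta_X$ has an $A_n$-lift, and
\[
\beta_Y\Psi\alpha_X\cong\cV_Y\otimes F(\cV_X\otimes-).
\]
Suppose that $\Psi$ agrees on objects with $\Phi$. Then $\beta_Y\Phi\alpha_X$
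agrees on objects with the right side. If $\Phi$ is Fourier-Mukai, this
contradicts Proposition \ref{propNon}. If $\Phi$ is topological then so is
$\beta_Y\Phi\alpha_X$, and Lemma \ref{lemTop} below gives the same
contradiction.
\end{proof}

\appendix
\section{Topological functors}\label{secTop}
\begin{lemma}\label{lemTop}
Let $Z\subset\PP^d$ be as in \S\ref{secP}. Every topological endofunctor $\Phi$
of $D^b(\PP^d)$ agrees with a Fourier-Mukai functor on all test objects.
\end{lemma}
\begin{proof}
Let $\PP^d_{\mathbb S}$ be the flat projective space over the sphere spectrum
\cite[\S5.4]{Lu}. Its base change to $k$ is $\PP^d$, and the line bundles
$\cO(m)$ and the monomial maps between them are defined on it. So
$\Perf(\PP^d)\simeq\Perf(\PP^d_{\mathbb S})\otimes\Perf(k)$. By the universal
property of this tensor product, the exact functor
\[
\Perf(\PP^d_{\mathbb S})\to\Perf(\PP^d),\qquad E\mapsto\Phi(E\otimes k)
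\]
extends to a $k$-linear exact endofunctor $\Phi'$ of the $\infty$-category
$\Perf(\PP^d)$. This is a Fourier-Mukai functor, and
$\Phi'(E\otimes k)\cong\Phi(E\otimes k)$.

All test objects have the form $E\otimes k$. Indeed $\cO_D(m)$ is the cone of an
integer linear combination of monomials, and $\cO_Z$ is a tensor product of $d$
such cones.
\end{proof}

\end{document}
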